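# A pro-ℓ Hom-form of Grothendieck's anabelian conjecture over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth variety and $Y$ a curve over a finite field of characteristic $p$, and let $\ell\ne p$ be a prime. Suppose that some $\ell$-covering of $Y$ dominates $\mathbb P^1\setminus\{0,1,\infty\}$. We prove that a non-degenerate homomorphism from $\pi_1(X)$ to the geometrically pro-$\ell$ fundamental group of $Y$ comes from a morphism exactly when it carries Frobenius elements to Frobenius elements. With the two primes $\ell$ and $p$, the same criterion holds for open homomorphisms and every affine hyperbolic curve $Y$. We deduce one-prime anabelian theorems in every dimension, and in particular answer a question of Saïdi and Tamagawa.

§0. Introduction
§1. Frobenius elements and two rigidity lemmas
§2. A pro-$\ell$ local system whose unit root is the coordinate
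§3. Algebraization of maps between sets of rational points
§4. Homomorphisms between geometrically pro-$\Sigma$ fundamental groups
§5. Isomorphisms in arbitrary dimension

## §0. Introduction

Let $k$ be a finite field with $q$ elements and characteristic $p$, and put $G_k=\mathrm{Gal}(\bar k/k)$. All varieties are smooth and geometrically connected. For a variety $X$ over $k$, write $\bar\pi(X)=\pi_1(X_{\bar k})$. For a set of primes $\Sigma$, replacing $\bar\pi(X)$ by its maximal pro-$\Sigma$ quotient gives an exact sequence
$$1\to\Delta_X^\Sigma\to\Pi_X^\Sigma\to G_k\to1 .$$
Fix a prime $\ell\neq p$. When $\Sigma=\{\ell\}$ we omit it from the notation.

The basic result over finite fields is the following.

**Theorem A (Tamagawa, Mochizuki, Saïdi–Tamagawa).** *If $\Sigma$ is sufficiently large, every isomorphism between the geometrically pro-$\Sigma$ tame fundamental groups of two hyperbolic curves over finite fields comes from an isomorphism of schemes.*

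For the set of all primes this is proved in [Tamagawa] and [Mochizuki2], and for the set of primes different from $p$ in [Saïdi-Tamagawa1]. In [Saïdi-Tamagawa3] it is proved under a largeness condition expressed in terms of the Jacobians. No set of density zero satisfies that condition.

Over number fields, by contrast, one prime is enough, and open homomorphisms can be treated as well as isomorphisms [Mochizuki1]. This suggests two questions.

**Question 0.1** ([Saïdi-Tamagawa3], Remark 0.3(ii)). Is a single prime enough over finite fields, assuming compatibility with Frobenius?

**Question 0.2.** Which homomorphisms $\alpha:\pi_1(X)\to\Pi_Y^\Sigma$ come from morphisms $X\to Y$?

All homomorphisms between fundamental groups will be continuous and compatible with the projections to $G_k$. We use two terms.

- $\alpha$ is *geometric* if it is conjugate under $\Pi_Y^\Sigma$ to $f_*$ for a dominant $k$-morphism $f:X\to Y$.
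- $\alpha$ is *point-theoretic* if, for all closed points $x$ of some dense open subset of $X$, it maps a decomposition group of $x$ into a decomposition group of a closed point of $Y$.

Geometric homomorphisms are point-theoretic. For proper curves and the set of all primes, Creutz and Voloch relate the converse to their conjecture on the étale descent obstruction for constant curves over function fields [Creutz-Voloch]. A birational Hom-form, for full absolute Galois groups and under further local hypotheses, is proved in [Saïdi-Tamagawa2].

Our main result proves the converse with one prime. Let $T=\mathbb P^1\setminus\{0,1,\infty\}$. Call a hyperbolic curve $Y$ *$\Sigma$-tripodal* if the covering attached to some open subgroup of $\Pi_Y^\Sigma$ has a non-constant morphism to $T$.

**Theorem B.** *Let $X$ be a variety over $k$ and $Y$ an $\{\ell\}$-tripodal curve over $k$. A homomorphism $\alpha:\pi_1(X)\to\Pi_Y$ which is non-trivial on $\bar\pi(X)$ is geometric if and only if it is point-theoretic.*

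Every affine hyperbolic curve of genus at most one is $\{\ell\}$-tripodal. So is every curve after the removal of finitely many points.

**Theorem C.** *Let $\Sigma$ be any set of primes containing $\ell$, and let $Y$ be a $\Sigma$-tripodal curve. An open homomorphism $\pi_1(X)\to\Pi_Y^\Sigma$ is geometric if and only if it is point-theoretic. If $\{\ell,p\}\subset\Sigma$, this applies to every affine hyperbolic curve $Y$.*

For isomorphisms, the Lefschetz formula supplies the point-theoretic property.

**Theorem D.** *Let $U,V$ be varieties over $k$ of positive dimension, each admitting a closed immersion into a power of $T$. Suppose that there is an isomorphism $\Pi_V\cong\Pi_U$ under which corresponding coverings have points over the same finite fields. Then there is a universal homeomorphism $V\to U$ over $k$.*

The hypothesis holds if corresponding coverings have equal zeta functions. It also holds if their geometric $\ell$-adic cohomology groups are isomorphic $G_k$-modules, and hence if $U$ and $V$ have the same geometrically pro-$\ell$ étale homotopy type over $k$. For pro-$\ell$ $K(\pi,1)$ varieties it holds for every isomorphism $\Pi_V\cong\Pi_U$. When $k\ne\mathbb F_2$, every variety has a basis of open subsets of the kind allowed in Theorem D.

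The idea of passing from a Hom-form for curves to subvarieties of products of curves is due to [Schmidt-Stix], in characteristic zero. In positive characteristic, configuration spaces are treated in [Hoshi-Sawada-Tsujimura], using full tame fundamental groups.

Combining Theorem B with cuspidalization answers Question 0.1.

**Theorem E.** *Let $X,Y$ be arbitrary hyperbolic curves over $k$. Every isomorphism $\Pi_X\cong\Pi_Y$ over $G_k$ is induced, up to an inner automorphism, by an isomorphism of schemes.*

We now describe the proof of Theorem B. The difficulty with one prime is that Kummer theory sees only the $\ell$-primary part of the value of a function. Along the $\mathbb Z_\ell$-extension of $k$, this part ranges over about $\log Q$ elements in a field with $Q$ elements. We recover the missing information from $p$-adic properties of Frobenius eigenvalues. Fix $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$ and a ring homomorphism $\overline{\mathbb Z}\to\bar k$, with kernel $\mathfrak p$.

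**Theorem F.** *Let $N>p$ be a power of $\ell$, and let $\kappa=\mathbb F_p(\mu_N)$. There is a $\overline{\mathbb Q}_\ell$-representation $\rho_N$ of $\pi_1(T_\kappa)$, with pro-$\ell$ image, such that for every finite field $F\supset\kappa$ and every $y\in T(F)$,*
$$\det(1-Z\rho_N(\gamma_y))\in\overline{\mathbb Z}[Z],\qquad \det(1-Z\rho_N(\gamma_y))\equiv1-\mathrm N_{F/\kappa}(y)\,Z\pmod{\mathfrak p}.$$
*Here $\gamma_y$ is the geometric Frobenius element of $y$ over $F$.*

A point-theoretic homomorphism to $\Pi_T$ gives maps of sets $\phi:X(F)\to T(F)$. We pull $\rho_N$ back to $X$ and take the unit-root part of its crystalline companion. This shows that $x\mapsto \mathrm N_{F/\kappa}(\phi(x))$ is given by a unit on $X$, although one of very large degree. A recurrence argument for the exponents of these units then shows that $\phi$ is algebraic up to a power of Frobenius.

§1 contains the group theory. Theorem F is proved in §2, and the recurrence argument occupies §3. Theorems B and C are proved in §4, and Theorems D and E in §5.

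**Remark 0.3.** We do not prove that open homomorphisms are automatically point-theoretic, so the unconditional pro-$\ell$ Hom-form is not settled here. Theorems B and C also do not cover proper targets.

## §1. Frobenius elements and two rigidity lemmas

For a finite extension $F/k$ and $x\in X(F)$, let $\gamma_x\in\pi_1(X)$ be the image of the geometric Frobenius of $F$ under the section defined by $x$. We write $\sim$ for conjugacy under the geometric fundamental group, so that $\gamma_x$ is well defined up to $\sim$. Conjugation by an element above $\sigma\in G_k$ takes $\gamma_x$ to $\gamma_{\sigma x}$.

We use the Chebotarev theorem in the following form. Fix a finite quotient of $\pi_1(X)$. For large $F$, each $\sim$-class in the Frobenius coset of $F$ is the class of $\gamma_x$ for a proportion of $x\in X(F)$ bounded away from zero.

**Definition 1.1.** Let $Y$ be a hyperbolic curve, and let $\tilde Y\to Y$ be a connected Galois pro-étale covering which dominates $Y_{\bar k}$. We call $\Pi=\mathrm{Gal}(\tilde Y/Y)$ *$\ell$-closed* if $\tilde Y$ has no connected $\mathbb Z/\ell$-covering. For example, $\Pi_Y^\Sigma$ is $\ell$-closed if $\ell\in\Sigma$.

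A *restriction* of $\alpha:\pi_1(X)\to\Pi$ is the induced map $\pi_1(X')\to\Pi'$, where $X'\to X$ is étale, $X'$ is connected, and $\Pi'\subset\Pi$ is an open subgroup containing the image of $\pi_1(X')$ and having the same image in $G_k$. We regard a restriction as defined over the constant field of $X'$.

The terms "geometric" and "point-theoretic" make sense for any such $\Pi$. An element of $\Pi$ above the Frobenius of $F$ is of the form $\gamma_y$, with $y\in Y(F)$, exactly when it fixes a closed point of $\tilde Y$. Hence restrictions of point-theoretic homomorphisms are point-theoretic.

**Lemma 1.2.** *Let $\Pi$ be $\ell$-closed. If some restriction of $\alpha:\pi_1(X)\to\Pi$ is geometric, then so is $\alpha$.*

*Proof.* Put $K=k(X)$, and let $\tilde L$ be the function field of $\tilde Y$. By hypothesis there is a $k$-embedding $\iota:\tilde L\to K^{\rm sep}$ with $g\iota=\iota\alpha(g)$ for all $g$ in an open normal subgroup $H\subset G_K$. For any $g\in G_K$, the embedding $\iota'=g\iota\alpha(g)^{-1}$ is also $H$-equivariant. It agrees with $\iota$ on $\bar k$, because $G_k$ is abelian.

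Let $Y'$ be a finite subcovering of $\tilde Y/Y_{\bar k}$ whose compactification $C$ has genus at least two. Such subcoverings are cofinal. The two embeddings define dominant $\bar k$-morphisms $u,u':X'\to C$, where $X'$ is étale over $X_{\bar k}$ and $G_{\bar k(X')}\subset H$.

As $\Pi$ is $\ell$-closed, both induced maps $\pi_1(X')\to T_\ell(J_C)$ are determined by $\alpha$. They are therefore equal, and $u-u':X'\to J_C$ is constant. Translation by this constant is an automorphism of $C$ acting trivially on its Jacobian, so it is the identity. Thus $\iota'=\iota$.

It follows that $\iota$ is $G_K$-equivariant. It defines a dominant rational map $f:X\dashrightarrow Y$ which induces $\alpha$ up to conjugation.

To see that $f$ is a morphism, take $X'$ to be a component of the finite étale covering of $X_{\bar k}$ obtained from $Y'$ through $\alpha$. The lift $X'\dashrightarrow C$ of $f$ is regular, by Weil's extension theorem. Suppose its image met a cusp of $Y'$. Then the inertia group of some prime divisor of $X'$ would map onto an open subgroup of the $\ell$-part of the cuspidal inertia group, which is infinite. This is impossible, since $\alpha$ factors through $\pi_1(X)$. ∎

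**Notation 1.3.** Assume that $\mu_{\ell^2}\subset k$, so that $k_\infty=k(\mu_{\ell^\infty})$ is the $\mathbb Z_\ell$-extension of $k$. Let $m$ be the prime-to-$\ell$ part of $[k:\mathbb F_p(\mu_\ell)]$. It is the order of
$$\Gamma_k=\mathrm{Gal}\bigl(k_\infty/\mathbb F_p(\mu_{\ell^\infty})\bigr),$$
and it does not change when $k$ is enlarged inside $k_\infty$.

For a finite subextension $F$ of $k_\infty/k$, put $Q=\#F$. Let $N$ be the $\ell$-part of $Q-1$, and put $\kappa=\mathbb F_p(\mu_N)$. Then $\mathrm{Gal}(F/\kappa)\cong\Gamma_k$, so $[F:\kappa]=m$.

We let $F$ run through an infinite set of such fields. "Almost all $x\in X(F)$" means all but $o(Q^{\dim X})$ of them.

**Lemma 1.4.** *Let $Y$ be a hyperbolic curve such that $G_k$ acts trivially on $H^1(Y_{\bar k},\mathbb F_\ell)$. Let $\alpha:\pi_1(X)\to\Pi_Y$ be a homomorphism, and let $s$ be an integer independent of $F$.*

(i) *Suppose that, for each $F$, the elements $\alpha(\gamma_x)$ lie in at most $s$ classes for almost all $x\in X(F)$. Then $\alpha$ is trivial on $\bar\pi(X)$.*

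(ii) *Let $f_1,\dots,f_s:X\to Y$ be dominant $k$-morphisms, not necessarily distinct. Suppose that for each $F$ there are $\sigma_{1,F},\dots,\sigma_{s,F}\in G_k$ such that, for almost all $x\in X(F)$,*
$$\alpha(\gamma_x)\sim\gamma_{\sigma_{i,F}f_i(x)}\quad\text{for some }i.$$
*Then $\alpha$ is geometric.*

*Proof.* The image $P$ of $\Pi_Y$ in $\mathrm{Aut}(\Delta_Y)$ is a pro-$\ell$ group. It contains $\Delta_Y$, since $\Delta_Y$ has trivial centre.

Consider a fixed finite $\ell$-group quotient of $\pi_1(X)$. For large $F$, the Frobenius coset of $F$ has the same image in it as $\bar\pi(X)$. By the Chebotarev theorem, every $h\in\bar\pi(X)$ therefore has the same image, up to $\sim$, as $\gamma_x$ for some non-exceptional $x\in X(F)$.

(i) The image of $\bar\pi(X)$ in any finite quotient of $P$ meets at most $s$ conjugacy classes. Its exponent is thus at most $\ell^s$. Since $\Delta_Y$ is torsion-free, the assertion follows.

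(ii) After passing to a subsequence, assume that $\sigma_{i,F}\to\sigma_i$. Let $\beta_i$ be $f_{i*}$ followed by conjugation by a lift of $\sigma_i$. For a finite quotient $P_0$ of $P$, apply the observation above to
$$(\alpha,\beta_1,\dots,\beta_s):\pi_1(X)\to P_0^{s+1}.$$
Letting $P_0$ vary and using compactness, we find that each $h\in\bar\pi(X)$ satisfies $\alpha(h)\sim\beta_i(h)$ for some $i$.

Let $\Delta'\subset\Delta_Y$ be an open normal subgroup whose covering has genus at least two. The group $A=(\Delta')^{\rm ab}$ is torsion-free, and $\Delta_Y/\Delta'$ acts faithfully on it. Let $H\subset\bar\pi(X)$ be the intersection of the inverse images of $\Delta'$ under $\alpha$ and the $\beta_i$. Then $H$ is the union of the finitely many closed subgroups
$$\{h\in H:\ \alpha(h)=g\beta_i(h)g^{-1}\text{ in }A\},\qquad 1\le i\le s,\quad g\in\Delta_Y/\Delta'.$$
One of them is open. It equals $H$, because $A$ is torsion-free.

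For this pair $(i,g)$ and any $w\in\bar\pi(X)$, the elements $\alpha(w)$ and $g\beta_i(w)g^{-1}$ act in the same way on the image of $H$ in $A$. That image is open, since $f_i$ is dominant. Hence $\alpha\equiv g\beta_ig^{-1}\pmod{\Delta'}$ on $\bar\pi(X)$. By compactness, $\alpha=g\beta_ig^{-1}$ on $\bar\pi(X)$ for some $i$ and some $g\in\Delta_Y$.

Finally, for $w\in\pi_1(X)$, the element $\alpha(w)^{-1}g\beta_i(w)g^{-1}$ lies in $\Delta_Y$ and centralizes an open subgroup of $\Delta_Y$. It is trivial, by the same faithfulness. ∎

## §2. A pro-ℓ local system whose unit root is the coordinate

Congruences between character sums and truncated hypergeometric series go back to Igusa and Dwork; see [Adolphson-Sperber] for a general treatment. We choose the parameters so that all the truncated series but one, in each period of Frobenius, are equal to $1$.

*Proof of Theorem F.* Using the automorphism $y\mapsto1-y$ of $T$, it suffices to obtain $\mathrm N_{F/\kappa}(1-y)$ in place of $\mathrm N_{F/\kappa}(y)$.

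*Step 1: the sheaf.* Put $c=\lfloor N/p\rfloor\ge1$. Form a list $b_1,\dots,b_r$ by taking $p-1$ copies of every integer $b$ with $c<b<N$, and one further copy of $c+1$. Let $a_j$ be the residue of $pb_j$ modulo $N$, so that $0<a_j<N$. Define a non-trivial character $\chi_j:\kappa^\times\to\mu_N(\overline{\mathbb Z})$ by
$$\chi_j(z)\equiv z^{a_j(\#\kappa-1)/N}\pmod{\mathfrak p}.$$

Let $\mathcal L$ be the Kummer sheaf on $T^r$ with trace function $\prod_j\chi_j(1-z_j)$, and let $\varpi:T^r\to\mathbb G_m$ be the product map. Up to a shift and a constant twist, $R\varpi_!\mathcal L$ is Katz's hypergeometric complex for the disjoint lists $(1,\dots,1)$ and $(\chi_1,\dots,\chi_r)$. By [Katz], Theorem 8.4.2, it is concentrated in degree $r-1$ and is lisse on $T$. Let $\rho$ be the resulting representation.

Let $y\in T(F)$, with $\#F=Q=p^n$. The $L$-function of $\mathcal L$ on $\varpi^{-1}(y)$ is
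$$L(Z)=\det(1-Z\rho(\gamma_y))^{(-1)^r}.$$
Its Euler product shows that the determinant has integral coefficients.

*Step 2: the image is pro-$\ell$.* Modulo the maximal ideal of $\overline{\mathbb Z}_\ell$, the series $L(Z)$ is the zeta function of $\varpi^{-1}(y)$. Over a field with $Q'$ elements this variety has
$$\frac{(Q'-2)^r-(-1)^r}{Q'-1}$$
points. This is an integral polynomial in $Q'$, so the zeta function is a product of integral powers of terms $1-Q^iZ$. As $Q\equiv1\pmod\ell$, every $\rho(\gamma_y)$ is residually unipotent. By the Chebotarev theorem the residual image is an $\ell$-group. Hence the image is pro-$\ell$.

*Step 3: reduction modulo $\mathfrak p$.* Put $A_j=a_j(Q-1)/N$ and $g(z)=\prod_j(1-z_j)^{A_j}$. Let $\tilde y$ be the Teichmüller lift of $y$, and set
$$S_e=\sum_{\substack{z\in(\mu_{Q^e-1})^r\\ z_1\cdots z_r=\tilde y}}g(z)g(z^Q)\cdots g(z^{Q^{e-1}}),$$
where the sum is taken in the Witt ring of $\bar k$. Comparing Euler products gives
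$$L(Z)\equiv\exp\Bigl(\sum_{e\ge1} S_eZ^e/e\Bigr)\quad\text{in }\bar k[[Z]].$$

The polynomial being summed has degree less than $Q^e-1$ in each variable. So only its monomials $(z_1\cdots z_r)^\nu$ contribute. Since $A_j<Q$, their coefficients factor according to the base-$Q$ digits of $\nu$. Therefore
$$S_e=(Q^e-1)^{r-1}B^e,\qquad B=\sum_{\nu=0}^{Q-1}\tilde y^{\,\nu}\prod_{j=1}^r(-1)^\nu\binom{A_j}{\nu}.$$
Expanding $(Q^e-1)^{r-1}$ and exponentiating gives $L(Z)\equiv(1-BZ)^{(-1)^r}$. Hence
$$\det(1-Z\rho(\gamma_y))\equiv1-BZ.$$

*Step 4: the digits.* Write $A_j=\sum_{i<n}d_{ij}p^i$ in base $p$. The periodic expansion of $a_j/N$ gives
$$d_{ij}=\bigl\lfloor p\cdot(p^{-i}b_j\bmod N)/N\bigr\rfloor .$$
By Lucas' theorem,
$$B\equiv\prod_{i<n}H_i(y^{p^i}),\qquad H_i(t)=\sum_{\nu<p}t^\nu\prod_j(-1)^\nu\binom{d_{ij}}\nu\in\mathbb F_p[t].$$

Suppose that $p^i\equiv1\pmod N$. Then all $d_{ij}$ are non-zero, and the digit belonging to $c+1$ is $1$. Our choice of multiplicities gives $H_i(t)=1-t$.

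Suppose instead that $w=p^i\bmod N$ is not $1$. We claim that multiplication by $w$ modulo $N$ does not preserve $I=\{1,\dots,c\}$. Otherwise $2\le w\le c$. Then $b'=\lfloor c/w\rfloor+1$ lies in $I$, while $c<wb'\le2c<N$, a contradiction. Thus some $b_j$ satisfies $p^{-i}b_j\bmod N\in I$. For this $j$ we have $d_{ij}=0$, and so $H_i=1$.

Consequently
$$B\equiv\prod_{i<n,\ p^i\equiv1\ (N)}(1-y)^{p^i}=\mathrm N_{F/\kappa}(1-y).\qquad∎$$

**Corollary 2.1.** *Use Notation 1.3. If $y,y'\in T(F)$ and $\gamma_y\sim\gamma_{y'}$ in $\Pi_T$, then $y'\in\Gamma_k\,y$.*

*Proof.* Let $R\ge m$ be a power of $\ell$, and consider the covering
$$T_R=\mathbb G_m\setminus\mu_R\to T,\qquad \tau\mapsto\tau^R.$$
Enlarge $F$ inside $k_\infty$ so that $N>\max(p,R)$ and $y$ lifts to $\tau\in T_R(F)$. Then $y'$ has a lift $\tau'\in T_R(F)$ with $\gamma_{\tau'}\sim\gamma_\tau$ in $\Pi_{T_R}$.

For $\zeta\in\mu_R$, pull back $\rho_N$ by the morphism $T_R\to T$, $\tau\mapsto 1-\tau/\zeta$. This gives $\mathrm N_{F/\kappa}(\zeta-\tau)=\mathrm N_{F/\kappa}(\zeta-\tau')$. So the characteristic polynomials of $\tau$ and $\tau'$ over $\kappa$, which are monic of degree $m$, agree at $R$ points. They are equal, and the assertion follows. ∎

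**Proposition 2.2.** *Let $X$ be a variety over a finite field containing $\kappa$, and let $W$ be a lisse $\overline{\mathbb Q}_\ell$-sheaf on $X$. Suppose that for every point $x$ with values in a finite field, $\det(1-Z\gamma_x\mid W)$ has coefficients in $\overline{\mathbb Z}$ and is congruent modulo $\mathfrak p$ to $1-u(x)Z$, with $u(x)\in\kappa^\times$. Then there is a character $\pi_1(X)\to\kappa^\times$ taking every $\gamma_x$ to $u(x)$.*

*Proof.* First let $X$ be a curve. Choose an isomorphism $\overline{\mathbb Q}_\ell\cong\overline{\mathbb Q}_p$ which induces the place $\mathfrak p$. By [Abe], Theorem 4.4.1, an irreducible lisse sheaf with determinant of finite order has a crystalline companion, that is, an overconvergent $F$-isocrystal with the same Frobenius characteristic polynomials. Applying this to constant twists of the constituents of $W$ gives a companion of $W$.

At every point its slopes are non-negative, and exactly one is zero. A vertex common to all the Newton polygons determines a convergent sub-$F$-isocrystal (Katz; [Kedlaya], Theorem 4.1). We thus obtain a unit-root subobject of rank one over the coefficient field. Unit-root convergent $F$-isocrystals correspond to continuous $p$-adic representations of $\pi_1(X)$ (Katz, Crew; [Kedlaya], Theorem 3.7). Reducing the resulting character proves the assertion for curves.

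For general $X$, embed $\kappa^\times$ in the multiplicative group of an $\ell$-adic field. By [Drinfeld], Theorem 2.5, a system of Frobenius polynomials on a smooth variety comes from a lisse sheaf if its pullback to every smooth curve comes from a tame lisse sheaf. Our characters on curves have order prime to $p$, so they are tame, and the theorem applies. ∎

## §3. Algebraization of maps between sets of rational points

We use Notation 1.3. Let $R\ge2m$ be a power of $\ell$ with $\mu_R\subset k$. Put $S=\mu_R\cup\{0\}$, so that $T_R=\mathbb A^1\setminus S$.

**Proposition 3.1.** *Let $X$ be an affine variety over $k$ of dimension $d\ge1$. For each large $F$, let $\phi_F:X(F)\to T_R(F)$ be a map of sets. Suppose that for each $\zeta\in S$ there is $U_\zeta\in F^\times\cdot\mathcal O(X)^\times$, depending on $F$, with*
$$\mathrm N_{F/\kappa}(\zeta-\phi_F(x))=U_\zeta(x)\qquad(x\in X(F)).$$
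*Then one of the following holds along an infinite set of fields $F$.*

(a) *The map $\phi_F$ takes a bounded number of values on almost all of $X(F)$.*

(b) *There is a finite set $\mathcal B$ of dominant morphisms $X_{k_\infty}\to T_R$, independent of $F$, with the following property. For each $F$ there are at most $m$ pairs $(b,\sigma)\in\mathcal B\times\mathrm{Aut}(\bar k)$ such that almost every $x\in X(F)$ satisfies $\phi_F(x)=\sigma(b(x))$ for one of these pairs.*

*Proof.* Let $P_{x,j}(Z)\in\kappa[Z]$ be the characteristic polynomial of $\phi_F(x)^{q^j}$ over $\kappa$. It is monic of degree $m$, and
$$P_{x,j}(\zeta)=U_\zeta(x)^{q^j}\qquad(\zeta\in S).$$

*Step 1: a point in general position.* Let $J$ be the maximum of $[k(\phi_F(x)):k]$ over $x\in X(F)$, attained at $x_0$. If $J$ is bounded along infinitely many $F$, then (a) holds. So assume that $J\to\infty$.

The polynomials $P_{x_0,j}$, for $0\le j<J$, are pairwise coprime. Indeed, suppose that $\sigma_1\in\mathrm{Gal}(F/k)$ and $\sigma_2\in\mathrm{Gal}(F/\kappa)$ agree on $\phi_F(x_0)$. They commute and have coprime orders, so both fix it.

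*Step 2: functions of small degree.* The group $\mathcal O(X)^\times$ is finitely generated, say by $u_1,\dots,u_n$. Let $\mathcal M(H)$ be the $F$-span of the monomials $u^e$ with all $|e_i|\le H$. By Bézout's theorem and the elementary bound for rational points, a non-zero function in $\mathcal M(H)$ has $O(HQ^{d-1})$ zeros in $X(F)$. On the other hand, $\#X(F)=(1+o(1))Q^d$. Hence there is $\delta>0$ such that, for large $F$,
$$\text{a function in }\mathcal M(\delta Q)\text{ which vanishes on }X(F)\text{ is zero.}\tag{1}$$

Fix $\varepsilon>0$ with $2m(q+3)\varepsilon<\delta$. Write $U_\zeta=c_\zeta u^{e_\zeta}$, and consider the points
$$\theta_j=\Bigl(\frac{q^je_\zeta}{Q-1}\Bigr)_{\zeta\in S}\in(\mathbb R/\mathbb Z)^{n\cdot\#S},\qquad 0\le j<J.$$
Divide this torus into $\beta$ boxes of side at most $\varepsilon$, with $\beta$ independent of $F$. Call $j$ *good* if some $\theta_{j'}$ with $j'\ne j$ lies in the same box as $\theta_j$. At most $\beta$ indices are not good.

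If $\theta_j$ and $\theta_{j'}$ share a box, then reducing exponents modulo $Q-1$ gives units $r_\zeta\in\mathcal M(\varepsilon Q)$ such that
$$P_{x,j}(\zeta)=r_\zeta(x)P_{x,j'}(\zeta)\qquad(x\in X(F),\ \zeta\in S).\tag{2}$$

Regard the equations $A(\zeta)=r_\zeta A'(\zeta)$, for $\zeta\in S$, as a linear system in the $2m$ free coefficients of monic polynomials $A,A'$ of degree $m$. At every $x\in X(F)$ it has the solution $(P_{x,j},P_{x,j'})$.

At $x_0$ this solution is unique. Indeed, for any solution the polynomial $AP_{x_0,j'}-A'P_{x_0,j}$ has degree less than $2m$ and vanishes on $S$. It is therefore zero, and coprimality gives uniqueness.

Some minor $D_j\in\mathcal M(2m\varepsilon Q)$ of size $2m$ is consequently non-zero. Cramer's rule gives a monic polynomial $A_j\in F(X)[Z]$, with coefficients in $D_j^{-1}\mathcal M(2m\varepsilon Q)$, such that
$$A_j(x;Z)=P_{x,j}(Z)\quad\text{whenever }x\in X(F),\ D_j(x)\ne0.\tag{3}$$

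*Step 3: recurrence.* Suppose that $j$ and $j+1$ are good. By (3), the coefficients of $A_{j+1}$ agree with the $q$-th powers of those of $A_j$ at all $F$-points outside the zeros of $D_jD_{j+1}$. Clear denominators, multiply by $D_jD_{j+1}$, and apply (1). We find that they agree identically.

For large $F$ there are $\beta+1$ consecutive good indices. Two of them, $j'<j$, share a box. By (1), (2) and (3), we have $A_j(\zeta)=r_\zeta A_{j'}(\zeta)$ identically. Therefore
$$A_{j'}(\zeta)^{\,q^{j-j'}-1}=r_\zeta .$$
Since $X$ is normal, each $A_{j'}(\zeta)$ is a unit. By interpolation, the coefficients of $A_{j'}$ are regular.

The exceptional set in (3) has $O(\varepsilon Q^d)$ elements. Let $\varepsilon$ tend to zero sufficiently slowly with $F$. For each large $F$ we obtain an integer $j$ and a monic polynomial $A\in\mathcal O(X_F)[Z]$ of degree $m$ such that
$$A(\zeta)\in\mathcal O(X_F)^\times\ \ (\zeta\in S),\qquad A(x;Z)=P_{x,j}(Z)\ \text{ for almost all }x.\tag{4}$$

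*Step 4: finiteness of the roots.* Suppose that $A$ has a root in $\bar k$. Then $\phi_F(x)^{q^j}$ is conjugate to that root over $\kappa$ for almost all $x$. If this happens for infinitely many $F$, then (a) holds. So assume that every root $a$ of $A$ is non-constant.

Write $a=b^{p^e}$ with $e\in\mathbb Z$, where $b$ is separable over $\bar k(X)$ and $db\ne0$. The minimal polynomial $M$ of $b$ over $\bar k(X)$ has degree at most $m$. By (4), every root of $A$ is integral over $\mathcal O(X_{\bar k})$ and differs from each $\zeta\in S$ by a unit of the integral closure. As $S^p=S$, the same holds for every root of $M$. Thus $M(\zeta)\in\mathcal O(X_{\bar k})^\times$.

We now use logarithmic derivatives, as in Mason's treatment of the unit equation. The group $d\log\mathcal O(X_{\bar k})^\times$ is finitely generated and killed by $p$, so it is finite. Consider the rational function of $Z$, with values in differential forms,
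$$\frac{dM(Z)}{M(Z)}=-\sum_{M(b')=0}\frac{db'}{Z-b'},$$
where $d$ acts on the coefficients. Its numerator has degree less than $m$ and its denominator has degree at most $m$. It is therefore determined by its values on $S$, which lie in that finite group. It has a pole at $b$. Hence $b$ belongs to a finite set independent of $F$.

*Step 5: rationality of the roots.* Let $M_F$ be the minimal polynomial of $b$ over $F(X)$, and let $\nu$ be its degree. By (4), $A(x;Z)$ splits over $F$ for almost all $x$, and so does $M_F(x;Z)$.

The hypersurface $M_F=0$ in $X_F\times\mathbb A^1$ is irreducible over $F$. By Step 4, over $\bar k$ it belongs to a finite list. It has $(\nu+o(1))Q^d$ points over $F$, so the Lang–Weil estimate forces $\nu=1$ for large $F$.

Thus $b$ is a dominant morphism $X_F\to T_R$. By (4), for almost all $x$ the element $\phi_F(x)^{q^j}$ is the value at $x$ of one of the $m$ roots $b^{p^e}$ of $A$. This proves (b). ∎

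## §4. Homomorphisms between geometrically pro-Σ fundamental groups

Only the "if" parts of Theorems B and C need proof. By Lemma 1.2 we may replace $\alpha$ by a restriction at any stage. In the pro-$\ell$ case, non-triviality on $\bar\pi(X)$ survives this, because $\Delta_Y$ is torsion-free.

After shrinking $X$, we can choose for each finite field $F\supset k$ and each $x\in X(F)$ a point $\phi(x)\in Y(F)$ with
$$\alpha(\gamma_x)\sim\gamma_{\phi(x)}.$$

**Proposition 4.1.** *Theorem B holds for $Y=T$.*

*Proof.* Enlarge $k$ so that Notation 1.3 applies, and choose a power $R\ge2m$ of $\ell$. Adjoin $\mu_R$ and pass to a restriction with target $\Pi_{T_R}$. This requires only constant extensions of $\ell$-power degree, so $m$ is unchanged. The group $\mathrm{Pic}(X)$ is finitely generated [Kahn]. We may therefore also assume that $X$ is affine and that $\mathrm{Pic}(X)=0$.

Fix a large $F\subset k_\infty$ and $\zeta\in S$. For finite $F'\supset F$ and $x\in X(F')$, put
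$$v(x)=\mathrm N_{F'/\kappa}(\zeta-\phi(x)).$$
Let $\tau$ be the coordinate on $T_R$. Pull $\rho_N$ back to $T_R$ by $1-\tau/\zeta$ if $\zeta\ne0$, and by $\tau$ if $\zeta=0$. Then pull it back to $X_F$ by $\alpha$.

Theorem F shows that $v(x)$ does not depend on the choice of $\phi(x)$. Theorem F and Proposition 2.2 show that $v$ is a character of $\pi_1(X_F)$.

Put $M=\#\kappa-1$, and identify $F'^\times/F'^{\times M}$ with $\kappa^\times$ by the norm. Then $v$ is the evaluation map of a class $\xi\in H^1(X_F,\mu_M)$. For $\sigma\in G_k$, the point $\sigma\phi(x)$ is a permissible choice of $\phi(\sigma x)$. Hence $v(\sigma x)=\sigma v(x)$, and $\xi$ is Galois invariant by the Chebotarev theorem.

Since $\mathrm{Pic}(X)=0$ and $G_k$ has cohomological dimension one, the map
$$\mathcal O(X)^\times\to H^1(X_{\bar k},\mu_M)^{G_k}$$
is surjective. Thus $\xi$ is the Kummer class of $cu$ for some $c\in F^\times$ and $u\in\mathcal O(X)^\times$. In other words,
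$$v(x)=(c\,u(x))^{(Q-1)/M}\qquad(x\in X(F)).$$

Proposition 3.1 now applies. Case (a) is excluded by Lemma 1.4(i). In case (b), enlarge $k$ inside $k_\infty$ so that all members of $\mathcal B$ are defined over $k$. Every automorphism of $\bar k$ is an element of $G_k$ composed with a $p^e$-th power map, where $0\le e<[k:\mathbb F_p]$. So Lemma 1.4(ii) applies to the finitely many morphisms $b^{p^e}:X\to T_R$, each listed $m$ times. ∎

*Proof of Theorem B.* After restriction, we may assume that there is a non-constant separable $k$-morphism $h:Y\to T$. We may also assume that $k$ satisfies the hypotheses of Notation 1.3 and Lemma 1.4.

Suppose that $h_*\alpha$ is trivial on $\bar\pi(X)$. By Corollary 2.1, $h\circ\phi$ then takes at most $m$ values on each $X(F)$ with $F\subset k_\infty$. So $\phi$ takes at most $m\deg h$ values, which contradicts Lemma 1.4(i).

By Proposition 4.1, therefore, $h_*\alpha$ is the conjugate of $f_*$ by an element above some $\sigma_0\in G_k$, where $f:X\to T$ is dominant.

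The morphism $h$ is finite étale over a dense open subset of $T$. Choose a connected étale $X'\to X$ over which the pullbacks of this finite étale covering by $f^{p^e}$, for $0\le e<[k:\mathbb F_p]$, are all defined and split. Their sections give finitely many dominant $k$-morphisms $f_i:X'\to Y$. For $x\in X'(\bar k)$, every solution $y$ of $h(y)=f(x)^{p^e}$ is one of the $f_i(x)$.

Let $k'$ be the constant field of $X'$, and let $F$ be a finite subextension of $k'_\infty/k'$. By Corollary 2.1 over $k'$, each $x\in X'(F)$ satisfies
$$h(\phi(x))=\sigma f(x)\quad\text{for some }\sigma\in\Gamma_{k'}\sigma_0 .$$
Write $\sigma(z)=\sigma'(z^{q^jp^e})$, with $\sigma'\in G_{k'}$, $0\le j<[k':k]$ and $e$ as above. Since $h$ is defined over $k$, we get
$$\phi(x)=\sigma'\bigl((\mathrm{Fr}_Y^j\circ f_i)(x)\bigr)$$
for some $i$, where $\mathrm{Fr}_Y$ is the $q$-Frobenius endomorphism of $Y$. Only finitely many triples $(\sigma',j,i)$ occur. Lemma 1.4(ii) and Lemma 1.2 complete the proof. ∎

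*Proof of Theorem C.* Again assume that $Y$ has a non-constant separable morphism $h$ to $T$. Let $\Delta'$ be an open subgroup of $\Delta^\Sigma_Y$ which is normal in $\Pi_Y^\Sigma$. Let $\Pi[\Delta']$ be the quotient of $\Pi_Y^\Sigma$ by the kernel of the map from $\Delta'$ to its maximal pro-$\ell$ quotient.

This group is $\ell$-closed. It has an open subgroup which is the geometrically pro-$\ell$ fundamental group of a covering of $Y$. By Theorem B and Lemma 1.2, the composite $\pi_1(X)\to\Pi[\Delta']$ is induced, up to conjugation, by a dominant morphism $f:X\to Y$.

There are only finitely many dominant morphisms $X\to Y$ up to powers of $\mathrm{Fr}_Y$. To see this, write $h\circ f=b^{p^e}$ with $db\neq0$. The function $b$ is determined by $d\log b$ and $d\log(1-b)$, which lie in a finite group. Since $h$ is separable, removing a power of $\mathrm{Fr}_Y$ from $f$ reduces $e$ modulo $[k:\mathbb F_p]$. For fixed $b$ and $e$ there are at most $\deg h$ choices of $f$.

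Composition with $\mathrm{Fr}_Y$ changes $f_*$ only by conjugation. So a single $f$ works for a cofinal family of subgroups $\Delta'$. By compactness, $\alpha$ is conjugate to $f_*$. The last assertion of the theorem follows from part (iii) of the next lemma. ∎

**Lemma 4.2.** (i) *Every curve has a dense open subset which is $\{\ell\}$-tripodal.*

(ii) *Affine hyperbolic curves of genus at most one are $\{\ell\}$-tripodal.*

(iii) *All affine hyperbolic curves are $\{\ell,p\}$-tripodal.*

*Proof.* For (i), remove three fibres of a non-constant function.

For (ii), work over $\bar k$. Genus zero is clear. In genus one, take a cusp as origin and pull back by multiplication by $\ell^2$. The quotient map by $\pm1$ then omits at least three values.

For (iii), some $\ell$-covering has at least two cusps. Their difference is torsion in the Jacobian, so this covering has a non-constant unit $u$. On the Artin–Schreier covering $w^p-w=u$, both $w$ and $1-w$ are units. ∎

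## §5. Isomorphisms in arbitrary dimension

The following argument is taken from [Tamagawa], §2.

**Lemma 5.1.** *Let $\alpha:\Pi_V\to\Pi_U$ be an isomorphism under which corresponding coverings have points over the same finite fields. Then for every $x\in V(F)$ there is $\phi(x)\in U(F)$ with $\alpha(\gamma_x)\sim\gamma_{\phi(x)}$.*

*Proof.* Let $D$ be the closed subgroup generated by $\gamma_x$. Let $\Delta'$ run through the open subgroups of $\Delta_V$ which are normal in $\Pi_V$. The covering attached to $D\Delta'$ has a point with residue field $F$. Hence so does the covering attached to $\alpha(D\Delta')$. The inverse limit of these finite non-empty sets of points is non-empty. Thus $\alpha(D)$ is contained in a decomposition group. ∎

By the Lefschetz formula and Poincaré duality, the existence of $F$-points on a covering is determined by the action of $G_k$ on its $\ell$-adic cohomology. This justifies the comments after Theorem D. In particular, Lemma 5.1 applies to every isomorphism between the groups of hyperbolic curves.

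*Proof of Theorem D.* Let $\alpha:\Pi_V\to\Pi_U$ be the isomorphism. By Lemma 5.1 and Theorem B, for each non-constant $h:U\to T$ there is $v:V\to T$ such that $h_*\alpha$ is conjugate to $v_*$. The same holds with the roles reversed.

Apply this to the non-constant coordinates of both closed immersions. We obtain pairs $(h_i,v_i)$, for $1\le i\le s$, such that $h_{i*}\alpha$ is conjugate to $v_{i*}$, and such that both
$$h=(h_i):U\to T^s,\qquad v=(v_i):V\to T^s$$
are closed immersions.

Let $F$ be a large finite subfield of $k(\mu_{\ell^\infty})$ containing $k(\mu_{\ell^2})$, with $\#F=Q=p^n$. By Corollary 2.1 over $k(\mu_{\ell^2})$, for each $i$ and each $x\in V(F)$ we have
$$h_i(\phi(x))=v_i(x)^{p^{j_i}},$$
where $j_i$ lies in a set of at most $m$ residues modulo $n$ independent of $x$. So a single tuple $(j_i)$ works for a proportion at least $m^{-s}$ of $V(F)$. For these points,
$$\bigl(v_1(x)^{p^{j_1}},\dots,v_s(x)^{p^{j_s}}\bigr)\in h(U).\tag{5}$$

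Since $h(U)$ is defined over $k$, (5) is unaffected by adding a common multiple of $[k:\mathbb F_p]$ to the $j_i$. Some cyclic gap between the $j_i$ has length at least $n/s$. We may therefore assume that
$$0\le j_i\le n-n/s+[k:\mathbb F_p].$$

Substitute the functions $v_i^{p^{j_i}}$ into a fixed system of equations for $h(U)$. The results have degree $O(Q^{1-1/s})$ and vanish on a fixed positive proportion of $V(F)$. For large $F$ they vanish identically.

We thus obtain a $k$-morphism $f:V\to U$ with $h_i\circ f=v_i^{p^{j_i}}$. It is a restriction of a finite radicial endomorphism of $T^s$, so it is finite and radicial. In particular $\dim V\le\dim U$, and equality holds by symmetry. Hence $f$ is surjective, and is a universal homeomorphism. ∎

To obtain the open subsets mentioned after Theorem D, take generators of the coordinate ring of an affine neighbourhood of a given closed point. If $k\neq\mathbb F_2$, we can add constants so that none of them takes the value $0$ or $1$ at that point. Then remove the loci where they take these values.

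*Proof of Theorem E.* We use the following cuspidalization theorem, proved in [Mochizuki2] and [Hoshi] for proper curves and in [Wakabayashi], §4, in general. An isomorphism $\alpha:\Pi_X\to\Pi_Y$ over $G_k$ lifts to an isomorphism between the geometrically pro-$\ell$ fundamental groups of the complements of the diagonals in $X\times X$ and $Y\times Y$, compatibly with both projections.

Let $y\in Y(k)$. By Lemma 5.1 there is $x\in X(k)$ with $\alpha(\gamma_x)\sim\gamma_y$. Taking the inverse images of the two decomposition groups under the first projections gives an isomorphism
$$\Pi_{X\setminus\{x\}}\cong\Pi_{Y\setminus\{y\}}$$
lying over $\alpha$.

Enlarge $k$ and repeat this step until three fibres of a non-constant function have been removed from $Y$. Lemma 5.1 and Theorem B show that the lifted isomorphism is geometric. By Lemma 1.2, the original $\alpha$ is induced by a dominant $k$-morphism $f:X\to Y$.

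Factor $f$ as a relative Frobenius $X\to X^{(p^e)}$ followed by a separable morphism $f_0:X^{(p^e)}\to Y$. Since $\Delta_X\cong\Delta_Y$, the curves have the same negative Euler characteristic. The Riemann–Hurwitz formula gives
$$-\chi(X)\ge-\deg(f_0)\,\chi(Y),$$
with equality only if $f_0$ is finite. So $f_0$ is an isomorphism.

Finally, $X^{(p^e)}$ is isomorphic to $X$ as a scheme, and the absolute Frobenius induces the identity on the fundamental group. Hence $\alpha$ is induced by an isomorphism of schemes $X\cong Y$. ∎
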